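# The classification of symmetric stable self-similar processes with stationary increments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the symmetric $\alpha$-stable self-similar processes with stationary increments, for all $0<\alpha<2$ and all exponents $H$, in terms of nonsingular actions of the affine group. Below the critical exponent we determine exactly which actions occur, and we give explicit formulas for all the processes attached to each action. In particular, every conservative flow without periodic points generates a process of the "fourth kind" of Pipiras and Taqqu. In the remaining case $\alpha=H=1$, we show that the processes are in bijection with Hochman's fractal distributions on the line. Finally, every one of these processes is the scaling limit of a causal linear process with i.i.d. innovations.

## 1. Introduction

A real process $(X(t))_{t\in\mathbb R}$ is *$H$-sssi* (self-similar with stationary increments, $H>0$) if
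$$\{X(at+b)-X(b)\}_t\overset d=\{a^HX(t)\}_t\qquad(a>0,\ b\in\mathbb R).$$
We consider symmetric $\alpha$-stable (S$\alpha$S) processes with $0<\alpha<2$. The letter $M$ denotes an S$\alpha$S random measure, so that $\mathbb E\exp(i\int f\,dM)=\exp(-\|f\|_\alpha^\alpha)$. Put
$$p=\min(1,\alpha),\qquad \beta=1/p,\qquad \kappa=H-1/\alpha .$$
Since $\|\cdot\|_\alpha^p$ is subadditive, a nonzero S$\alpha$S $H$-sssi process has $H\le\beta$.

### 1.1 Previous results

Rosiński [Ro], building on Hardin [Ha], classified *stationary* S$\alpha$S processes. They are given by a nonsingular flow, a sign cocycle and an arbitrary function in $L^\alpha$.

For sssi processes, Surgailis, Rosiński, Mandrekar and Cambanis [SRMC] obtained two groups of isometries, one for translations and one for dilations. The integrand now has to solve a functional equation. They left open for which groups a solution exists (see the remark after their Corollary 3.5).

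The most detailed structure theory is that of Pipiras and Taqqu [PT1–PT5]. It concerns *mixed moving averages*
$$X(t)=\int_Y\int_{\mathbb R}\big(g_y(t+u)-g_y(u)\big)\,M(dy,du).$$
For $1<\alpha<2$, [PT4] splits a self-similar mixed moving average into dissipative, fixed, cyclic and remaining parts. The first three have canonical forms. The remaining "fourth kind" was known through examples.

Outside mixed moving averages there are many families of examples [ST2, CS, J, DSW], but the full class has been described as "far from being understood" [BGP].

At the critical exponent $H=\beta$, the process is a random straight line if $\alpha>1$ and a Lévy motion if $\alpha<1$ [ST1, ST2]. For $\alpha=H=1$, Cohen and Samorodnitsky [CS, Remark 2.1] call it a long-standing challenge to describe processes other than sums of these two. They construct a one-parameter family.

### 1.2 Systems

Let $G$ be the group of maps $\gamma=(a,b):t\mapsto at+b$ with $a>0$. Write $\tau_b=(1,b)$ and $d_a=(a,0)$. Left Haar measure is $d\gamma=a^{-2}da\,db$, and $\int h(\gamma\gamma_0)\,d\gamma=a_0\int h\,d\gamma$ for $\gamma_0=(a_0,b_0)$.

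A **system** $(S,\mu,\rho)$ is a standard $\sigma$-finite measure space with a Borel right action of $G$ and a Borel map $\rho:S\times G\to\mathbb R\setminus\{0\}$ such that
$$\rho(s,\gamma\gamma')=\rho(s,\gamma)\rho(s\gamma,\gamma'),\qquad \int|\rho(s,\gamma)|^\alpha h(s\gamma)\,\mu(ds)=\int h\,d\mu\quad(h\ge0).\tag{1}$$
Thus $|\rho|^\alpha$ is the Radon–Nikodym cocycle, and a system is just a nonsingular action with a $\pm1$-valued cocycle. An isomorphism of systems is a nonsingular isomorphism of the actions under which the sign cocycles are cohomologous. For the standard passage between almost everywhere and strict identities, see [Z, Appendix B] and [KR].

A **kernel** over the system is a family $(f_t)_{t\in\mathbb R}$ in $L^\alpha(\mu)$ such that, for all $t$ and all $\gamma=(a,b)$,
$$f_{at+b}(s)-f_b(s)=a^H\rho(s,\gamma)f_t(s\gamma)\quad\text{a.e.}\tag{2}$$
Then $X(t)=\int f_t\,dM$ is $H$-sssi. The kernel is **minimal** if, on a conull set, the vectors $(f_t(s))_{t\text{ dyadic}}$ are nonzero and pairwise nonproportional.

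The following fact is of a known type [Ha, Ro, KR, Roy]. We prove it in Section 2.

**Proposition 1.** *Every S$\alpha$S $H$-sssi process is given by a minimal kernel over some system. The pair (system, kernel) is unique up to isomorphism.*

We call this the **canonical system** of the process. Classification therefore means answering two questions: which systems occur, and what are the solutions of (2)?

Stabilizers are closed subgroups of $G$. They divide $S$ into five invariant Borel sets.

| Type | Stabilizer |
|---|---|
| linear | contains all translations |
| fixed | all dilations about a point |
| cyclic | an infinite cyclic group of dilations about a point |
| wave | an infinite cyclic group of translations |
| free | trivial |

The list is complete. A subgroup without nontrivial translations is abelian, so its elements have a common fixed point. A subgroup whose translations form an infinite cyclic group consists of translations, because conjugation by $(a,b)$ multiplies translations by $a$.

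### 1.3 New results

**Theorem A (which systems occur).** *Let $0<H<\beta$. A system is the canonical system of an S$\alpha$S $H$-sssi process if and only if both of the following hold.*

1. *Its linear part is null, or $H=1$ and that part is a single atom.*
2. *Its fixed part is null, or $H<1$.*

*In particular, every system with discrete stabilizers occurs, for every $\alpha$ and every $H<\beta$.*

This answers the question of [SRMC] for $H<\beta$.

To describe the kernels, let $\Sigma\subset S$ be a Borel set whose *return sets* $\Lambda(s)=\{\lambda\in G:s\lambda\in\Sigma\}$ are countable. It carries a $\sigma$-finite *transverse measure* $m$ (Section 2), determined by
$$\int_S\sum_{\lambda\in\Lambda(s)}|\rho(s,\lambda)|^\alpha h(s\lambda,\lambda)\,\mu(ds)=\int_\Sigma\int_G h(y,\gamma)\,d\gamma\,m(dy)\qquad(h\geq0).\tag{3}$$

Let $V_r=\{(a,b):|\log a|<r,\ |b|<r\}$. Call $\Sigma$ *separated* if, for some $r>0$, we have $\Lambda(y)\cap V_r=\{\mathrm{id}\}$ for all $y\in\Sigma$. Call it *cocompact* if $\Sigma K=S$ for a compact $K$. By theorems of Kechris and Conley, every free Borel action has a separated cocompact Borel set [Sl, Section 2].

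A *pulse* is a compactly supported $\psi\in L^\alpha(\mathbb R)$ with
$$|\psi|_*:=\sup_{h>0}h^{-\beta}\|\psi(\cdot+h)-\psi\|_\alpha<\infty .$$
Examples are Lipschitz functions if $\alpha\ge1$ and step functions if $\alpha<1$. A *pulse field* is a jointly Borel family $(\psi_y)_{y\in\Sigma}$ of pulses, supported in a common bounded interval, with $\int|\psi_y|_*^\alpha\,m(dy)<\infty$.

**Theorem B (all the processes).** *Let $0<H<\beta$. Restricting the minimal kernel to the five types writes each S$\alpha$S $H$-sssi process as a sum of five independent $H$-sssi processes, unique in law. They have the following forms.*

1. ***Linear.*** *The process $tZ$ with $Z$ an S$\alpha$S variable. It vanishes unless $H=1$.*

2. ***Fixed.*** *A mixed moving average with $g_y(t)=c_1(y)t_+^\kappa+c_2(y)t_-^\kappa$, or $g_y(t)=c_1(y)\log|t|+c_2(y)1_{t>0}$ if $\kappa=0$. It vanishes unless $H<1$.*

3. ***Cyclic.*** *With control measure $m(dy)\,a^{-1}da\,db$,*
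$$X(t)=\int_Y\int_{D_y}a^{-H}\big(g_y(at+b)-g_y(b)\big)\,M(dy,da,db),\tag{4}$$
*where $g_y(c_yt)=\pm c_y^\kappa g_y(t)+\mathrm{const}$ for some $c_y>1$, and $D_y=\{1\le a<c_y\}$.*

4. ***Wave.*** *Formula (4), where $g_y(t+1)=\pm g_y(t)+\mathrm{const}$ and $D_y=\{0\le b<1\}$.*

5. ***Free.*** *Fix a separated cocompact set $\Sigma$ in a free system. The kernels over that system are exactly the sums*
$$f_t(s)=\sum_{\lambda=(a,b)\in\Lambda(s)}\rho(s,\lambda)\,a^H\Big[\psi_{s\lambda}\Big(\frac{t-b}a\Big)-\psi_{s\lambda}\Big(\frac{-b}a\Big)\Big],\tag{5}$$
*where $(\psi_y)$ is an arbitrary pulse field.*

*Conversely, each formula in 1–4 defines an $H$-sssi process whenever its integrand is in $L^\alpha$.*

The forms in 2 and 3 are those found by Pipiras and Taqqu for mixed moving averages. Harmonizable fractional stable motion is the wave with $g(t)=\cos\pi t$. The main point is part 5: the pulse field satisfies no equation, only an integrability condition that does not involve $H$. Different pulse fields may give the same kernel.

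**Corollary (mixed moving averages).** *Let $0<\alpha<2$.*

*(a) Every self-similar S$\alpha$S mixed moving average has a minimal mixed moving average representation, generated by a nonsingular flow in the sense of [PT4].*

*(b) Let $H<\beta$. Every nonsingular flow without fixed points, with any sign cocycle and any semi-additive functional, generates a minimal $H$-self-similar mixed moving average. If $H<1$, fixed points are allowed.*

So every conservative flow without periodic points occurs in the fourth kind, and (5) is a formula for all processes of that kind.

We turn to the critical case. For a Radon measure $\xi$ on $\mathbb R$ put $T_t\xi(B)=\xi(B+t)$, $D_c\xi(B)=\xi(cB)$ and $\xi^t=T_{-t}\xi$. A **fractal distribution** [Ho, KSS] is a probability law $P$ on Radon measures with $0$ in their support, taken modulo positive scalars, with two properties:

- $P$ is invariant under every $D_c$.
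- $P$ is *quasi-Palm*: $P(\mathcal B)=1$ if and only if, for $P$-a.e. $\xi$, we have $T_t\xi\in\mathcal B$ for $\xi$-a.e. $t$.

For $f=\sum\theta_i1_{(u_i,v_i]}$ write $X(f)=\sum\theta_i(X(v_i)-X(u_i))$.

**Theorem C (the case $\alpha=H=1$).** *The formula*
$$\mathbb Ee^{iX(f)}=\exp\Big(-\int P(d\xi)\int_J\frac{|\xi^t(f)|}{\xi^t(J)}\,dt\Big),\tag{6}$$
*where $J$ is any bounded open interval containing $\operatorname{supp}f$, defines a bijection between fractal distributions on $\mathbb R$ and laws of symmetric $1$-stable $1$-sssi processes with $X(1)$ standard Cauchy.*

The Dirac mass at $0$ gives Cauchy motion, and Lebesgue measure gives the straight line. The fractal distributions of self-similar measures and of Furstenberg's CP-processes [Ho] give many more.

The classical stable limits of linear processes are Lévy motion and linear fractional stable motion [A, KM]. Our last theorem shows that every process above is such a limit, including the nonergodic ones.

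**Theorem D (universality of linear processes).** *Let $X$ be any S$\alpha$S $H$-sssi process. There is a sequence $(c_j)_{j\ge0}\in\ell^\alpha$ with the following property. Let $\varepsilon_j$ be i.i.d. and symmetric, with $1-\mathbb Ee^{i\theta\varepsilon_0}\sim|\theta|^\alpha$ as $\theta\to0$, and let $Y_i=\sum_{j\ge0}c_j\varepsilon_{i-j}$. Then*
$$B_n^{-1}\sum_{i=1}^{\lfloor nt\rfloor}Y_i\longrightarrow X(t),\qquad t\ge0,$$
*in finite-dimensional distributions. Here $B_n=n^H$ if $H<\beta$, and $B_n=n^H(\log_2n)^{-1/(2\alpha)}$ if $H=\beta$.*

## 2. The canonical system

Let $w(t)=(1+|t|)^{-4}$. Let $E$ be the space of measurable functions $x$ on $\mathbb R$, modulo null sets and additive constants, with
$$\|x\|^\alpha=\iint|x(t)-x(u)|^\alpha w(t)w(u)\,dt\,du<\infty .$$
It is complete and separable for the metric $\|x-x'\|^p$. The group acts continuously on $E$ by
$$(x\cdot\gamma)(t)=a^{-H}x(at+b).$$
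The operator norms are locally bounded, and they grow at most polynomially along translations.

Let $\mathbb P$ be the projective space of $E$, and $[x]$ the class of $x\ne0$. A Borel function $\Phi$ on $E$ is *homogeneous* if $\Phi(cx)=|c|^\alpha\Phi(x)$ for all real $c$.

An S$\alpha$S $H$-sssi process is continuous in probability. It therefore has a representation $\int f_t\,dM$ on a standard space [ST2, Chapter 13]. Since $\|f_t-f_u\|_\alpha=|t-u|^H\|f_1\|_\alpha$, we may take $f$ jointly measurable. Its *path map* $F(s)=f_\cdot(s)$ satisfies
$$\int\|F\|^\alpha d\mu=\mathrm{const}\cdot\|f_1\|_\alpha^\alpha<\infty.\tag{7}$$

Let $\operatorname{med}(x,I)$ be the midpoint of the interval of medians of $x$ on an interval $I$. For every real $c$,
$$|\operatorname{med}(x,I)-c|^\alpha\le\frac2{|I|}\int_I|x-c|^\alpha.\tag{8}$$

**Lemma 2.** *(a) There are Borel maps $L$ and $L_t$, commuting with scalar multiplication, such that every representation satisfies $F=L((f_t)_{t\text{ dyadic}})$ and $f_t=L_t(F)$ a.e.*

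*(b) Two representations give the same law if and only if they give the same value of $\int\Phi(F)\,d\mu$ for every homogeneous $\Phi\ge0$.*

*Proof.* (a) The step functions $t\mapsto f_{2^{-n}\lfloor2^nt\rfloor}$ are within $O(2^{-nH})$ of $F$ in $L^\alpha(\mu;E)$. Hence they converge a.e., and their limit defines $L$. Similarly, by (8), we may take
$$L_t(x)=\lim_n\big(\operatorname{med}(x,[t,t+2^{-n}])-\operatorname{med}(x,[0,2^{-n}])\big).$$
Limits that do not exist are set to $0$.

(b) For "if", take $\Phi=|\sum\theta_iL_{t_i}|^\alpha$. For "only if", consider the image of $\mu(ds)|r|^{-1-\alpha}dr$ under $(s,r)\mapsto(rf_t(s))_{t\text{ dyadic}}$. Away from the origin it is a fixed multiple of the Lévy measure of $(X(t))_{t\text{ dyadic}}$, so the law determines it. It gives the set $\{\Phi\circ L>1\}$ the mass $\frac2\alpha\int\Phi(F)\,d\mu$. ∎

In particular, a kernel is minimal exactly when $F\neq0$ and $[F]$ is injective on a conull set.

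**Proof of Proposition 1.** Take any representation. Let $\sigma_F$ be the image of $\|F\|^\alpha\mu$ under $[F]$. By Lemma 2 this finite measure on $\mathbb P$ depends only on the law of $X$.

Choose a unit vector $e(s)$ in each class $s\in\mathbb P$, in a Borel way. Define a cocycle by $e(s)\cdot\gamma=\rho(s,\gamma)e(s\gamma)$. The map $F\cdot\gamma$ is the path map of $a^{-H}(f_{at+b}-f_b)$, which also represents $X$. Lemma 2(b), applied to $\Phi(x)=\|x\|^\alpha h([x])$, now gives (1) for $(\mathbb P,\sigma_F,\rho)$.

For homogeneous $\Phi\ge0$ we have $\int\Phi(e)\,d\sigma_F=\int\Phi(F)\,d\mu$. So $L_t(e)$ represents $X$. The identities
$$L((L_tx)_t)=x,\qquad L_{at+b}(x)-L_b(x)=a^HL_t(x\cdot\gamma)$$
hold for $x=F(s)$ a.e., hence also for $x=e(s)$ a.e. Thus $L_t(e)$ is a kernel with path map $e$, and it is minimal.

Finally, let $F$ be the path map of any minimal kernel for $X$. Then $F=h\cdot e([F])$ for a nonvanishing scalar function $h$. The map $[F]$ is an isomorphism onto $(\mathbb P,\sigma_F)$, and $h$ is a cohomology between the cocycles that identifies the two kernels. ∎

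**Strict equivariance.** For any kernel we may modify $F$ on a null set so that
$$F(s)\cdot\gamma=\rho(s,\gamma)F(s\gamma)\qquad\text{for all }s,\gamma.\tag{9}$$
Indeed, the set of $s$ for which $\gamma\mapsto\rho(s,\gamma)F(s\gamma)\cdot\gamma^{-1}$ is a.e. constant is invariant, and it is conull by (2) and Fubini's theorem. Redefine $F(s)$ as that constant on this set, and as $0$ elsewhere. We always use this version.

**The transverse measure.** The left side of (3) defines a measure on $\Sigma\times G$. It is $\sigma$-finite by the Lusin–Novikov theorem. By (1) and the identity $\Lambda(s\gamma)=\gamma^{-1}\Lambda(s)$, it is invariant under left translations of the second coordinate. It is therefore the product of a $\sigma$-finite measure $m$ and Haar measure.

## 3. The four types with stabilizers

**Lemma 3.** *Suppose that $Y\subset S$ is Borel and that $(y,u)\mapsto y\tau_u$ is a bijection from $Y\times\mathbb R$ onto $S$. Up to isomorphism, $\mu=m\otimes du$ and $\rho(\cdot,\tau_b)=1$. Then $\rho((y,u),d_a)$ does not depend on $u$, and every kernel has the form $f_t(y,u)=g_y(t+u)-g_y(u)$.*

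*Proof.* Put $h(y\tau_u)=\rho(y,\tau_u)$. Replace $\mu$ by $|h|^{-\alpha}\mu$, and $\rho(s,\gamma)$ by $h(s)\rho(s,\gamma)/h(s\gamma)$. Now $\rho(\cdot,\tau_b)=1$. By (1), $\mu$ is translation invariant, hence a product. The claim about $d_a$ follows from $\tau_ud_a=d_a\tau_{u/a}$. Finally, (9) gives $F(y,u)=g_y\cdot\tau_u$ with $g_y=F(y,0)$. ∎

**Linear type.** Suppose $[x]$ is fixed by all translations. Then $x\cdot\tau_b=e^{\theta b}x$ for some real $\theta$, and polynomial growth forces $\theta=0$. So every increment $x(\cdot+b)-x$ is constant, and $[x]$ is the class $\ell$ of $t\mapsto t$. Since $\rho(\ell,d_a)=a^{1-H}$, (1) allows $\ell$ to have positive mass only if $H=1$. In that case the one-point system has the minimal kernel $f_t=t$.

**Fixed type.** Let $Y$ be the set of points with stabilizer $\{d_a:a>0\}$. Lemma 3 applies, and $(y,u)d_a=(y,u/a)$. The map $a\mapsto\rho(y,d_a)$ is a homomorphism, hence positive, and (1) shows that it equals $a^{-1/\alpha}$. Thus (9) reads
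$$g_y(at)=a^\kappa g_y(t)+\mathrm{const}.$$
The constant is a cocycle in $a$. It is therefore a multiple of $1-a^\kappa$, or of $\log a$ when $\kappa=0$. This gives the functions in Theorem B(2).

For such a function $g\neq0$ and $H<\beta$, the integral $\int|g(u+1)-g(u)|^\alpha du$ is finite exactly when $H<1$. Indeed, the local singularities are integrable, and at infinity the integrand is $O(|u|^{H\alpha-1-\alpha})$. If $1\le H<\beta$, then $\kappa<0$ and this order is attained on at least one side.

So for $H\ge1$ every kernel vanishes on the fixed part. For $H<1$, choose the vectors $(c_1(y),c_2(y))$ pairwise nonproportional and $\alpha$-integrable. A path then determines $u$, from its singular point, and also $y$. This kernel is minimal.

**Cyclic and wave types.** Every orbit contains points whose stabilizer is generated by some $d_c$ with $c>1$, or by $\tau_1$, respectively. These points form a single periodic orbit of the dilation flow, or of the translation flow. Borel actions of the circle have Borel transversals. We obtain a Borel set $Y$ that meets each $G$-orbit once and whose points have such generators $\gamma_y$.

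Apply (3) with $\Sigma=Y$. Its left side does not change when $h(y,\gamma)$ is replaced by $|\rho(y,\gamma_y)|^\alpha h(y,\gamma\gamma_y)$. Hence, for $m$-a.e. $y$, $|\rho(y,\gamma_y)|^\alpha$ equals $1/c_y$ in the cyclic case and $1$ in the wave case. By (9), $g_y=F(y)$ satisfies the stated functional equation.

The set $D_y$ is a fundamental domain for left multiplication by $\gamma_y$. In (3) take $h(y,\gamma)=\Phi(g_y\cdot\gamma^{-1})1_{D_y}(\gamma^{-1})$. This gives
$$\int\Phi(F)\,d\mu=\int_Y\int_{D_y}\Phi(g_y\cdot(a,b))\,a^{-1}da\,db\,m(dy)$$
for homogeneous $\Phi\ge0$, which is (4).

Conversely, the functional equation makes the measure $\Phi(g_y\cdot(a,b))\,a^{-1}da\,db$ invariant under left multiplication by $\gamma_y$. So $D_y$ can be replaced by any right translate. Since $a^{-1}da\,db$ is right invariant, (4) is $H$-sssi.

This proves parts 1–4 of Theorem B. The five components are sssi and independent because the type sets are invariant and disjoint. Their laws are unique by Proposition 1.

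## 4. Sums of pulses

In Sections 4 and 5, $H<\beta$ unless stated otherwise. Sums of pulses have long been used to construct examples [OV, CM]. Lemma 5 is a nonlinear, equivariant relative of the atomic decomposition of Besov spaces [FJ].

If $\Sigma$ is separated with parameter $r$ and $K$ is compact, then $\#(\Lambda(s)\cap\gamma K)\le C(K,r)$ for all $s$ and $\gamma$. We use this repeatedly.

**Lemma 4.** *Let $\Sigma$ be separated with parameter $r$. Let $(\psi_y)$ be a pulse field supported in $[-R,R]$, and put $A^\alpha=\int|\psi_y|_*^\alpha dm$. Then (5) converges absolutely a.e. and defines a kernel. Its path map is $\sum_\lambda q_\lambda$, where $q_\lambda(s)=\rho(s,\lambda)\,\psi_{s\lambda}\cdot\lambda^{-1}$, and has norm at most $CA$ in $L^\alpha(\mu;E)$.*

*Moreover, for each $\eta>0$ and all sufficiently large compact $K$, the sum over $\lambda\notin K$ has norm at most $\eta A$. The constant $C$ and the required size of $K$ depend on the system and the field only through $r$ and $R$.*

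*Proof.* Put
$$J_j(u,t)=\sum_{\lambda:\,2^j\le a<2^{j+1}}|q_\lambda(t)-q_\lambda(u)|.$$
By separation, a bounded number of terms are nonzero. So $J_j^\alpha\le C\sum|q_\lambda(t)-q_\lambda(u)|^\alpha$, and (3) gives
$$\int J_j^\alpha\,d\mu\le C\int_\Sigma\int_{2^j}^{2^{j+1}}a^{H\alpha}\big\|\psi_y(\cdot+|t-u|/a)-\psi_y\big\|_\alpha^\alpha\,\frac{da}a\,m(dy).$$
Since $\|\psi_y\|_\alpha\le C|\psi_y|_*$, we obtain
$$\|J_j(u,t)\|_\alpha\le CA\,2^{jH}\min(1,2^{-j}|t-u|)^\beta.\tag{10}$$
The $p$-th powers are summable over $j\in\mathbb Z$, because $0<H<\beta$. This proves convergence. Equation (2) follows from $\Lambda(s\gamma)=\gamma^{-1}\Lambda(s)$ and the cocycle identity.

Now integrate against $w(t)w(u)$. Level $j$ has norm at most $CA\min(2^{jH},2^{-j(\beta-H)})$. This gives the norm bound, and it reduces the tail bound to finitely many levels. At a fixed level, the terms with $|b|>B$ vanish unless $\max(|t|,|u|)>B-2^{j+1}R$. By (10), their contribution tends to $0$ uniformly as $B\to\infty$. ∎

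The same computation gives two further facts. First, $\int\|\psi\cdot\gamma^{-1}\|^\alpha d\gamma<\infty$ for every pulse $\psi$. Second, (10) remains true if the pulse at $\lambda=(a,b)$ also depends on $a$, provided that $|\psi_y|_*$ is replaced by a bound uniform in $a$.

**Lemma 5.** *If $\Sigma$ is separated and cocompact, every kernel has the form (5).*

*Proof.* Choose a compact $K$ with $\Lambda(s)K=G$ for all $s$. Choose a compactly supported $\zeta\ge0$ on $G$ with $\zeta\ge1$ on $K$. Take $\zeta$ smooth if $\alpha\ge1$. If $\alpha<1$, take the indicator of a rectangle $[a_-,a_+)\times[-R,R)$.

Fix $s$, and let $x$ be a function representing $F(s)$. For $\lambda\in\Lambda(s)$ define
$$\theta_\lambda(\gamma)=\frac{\zeta(\lambda^{-1}\gamma)}{\sum_{\lambda'\in\Lambda(s)}\zeta(\lambda'^{-1}\gamma)},\qquad U(\gamma)=\sum_{\lambda\in\Lambda(s)}\theta_\lambda(\gamma)\operatorname{med}(x,\lambda[0,1]),$$
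$$q_\lambda(t)=-\int_0^\infty\theta_\lambda(a,t)\,d_aU(a,t),$$
where the last integral is a Stieltjes integral in $a$. The construction is equivariant by (9). Hence $q_\lambda=\rho(s,\lambda)\,\psi_{s\lambda}\cdot\lambda^{-1}$, where $\psi_y$ is $q_{\mathrm{id}}$ computed at $y\in\Sigma$.

*The $\psi_y$ form a pulse field.* Their supports lie in a common interval. On a fixed compact subset of $G$, a bounded number of $\lambda$ contribute to $U$. By (8), the corresponding medians differ from each other by at most $C\|x\|$.

If $\alpha\ge1$, the $\theta_\lambda$ have uniformly bounded first and second derivatives on that set. So $\psi_y$ has Lipschitz constant at most $C\|F(y)\|$. If $\alpha<1$, the $\theta_\lambda$ are constant on the cells of a rectangular grid with a bounded number of lines. So $\psi_y$ is a step function with a bounded number of steps, each of size at most $C\|F(y)\|$.

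In both cases $|\psi_y|_*\le C\|F(y)\|$. By (3) and (9),
$$|V_1|\int\|F(y)\|^\alpha m(dy)=\int\sum_{\lambda\in\Lambda(s)\cap V_1}\|F(s)\cdot\lambda\|^\alpha\,\mu(ds)<\infty .$$

*Their sum is $F$.* Restrict the integral defining $q_\lambda$ to $\epsilon<a\le N$. Since $\sum\theta_\lambda=1$, the truncated terms add up to $U(\epsilon,\cdot)-U(N,\cdot)$. The truncated pulses obey the same bound $C\|F(y)\|$. At each fixed level $j$ they coincide with the original pulses once $\epsilon$ is small and $N$ is large. By (10),
$$U(\epsilon,\cdot)-U(N,\cdot)\to\sum_\lambda q_\lambda\quad\text{in }L^\alpha(\mu;E)\qquad(\epsilon\to0,\ N\to\infty).$$

On the other hand, (8) and the local description of $U$ give, for $0<h\le1$,
$$\int_0^1|U(1,t)-x(t)|^\alpha dt\le C\|x\|^\alpha,\qquad\int_0^1|U(1,t+h)-U(1,t)|^\alpha dt\le Ch^{\beta\alpha}\|x\|^\alpha.$$
Integrate over $s$. By translation equivariance, the $\mu$-integrals of the two integrands are a.e. constant in $t$. The second bound extends to all $h>0$ by subadditivity, since $\beta p=1$. Dilation equivariance then gives, in $L^\alpha(\mu)$ and for a.e. $t$,
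$$\|U(a,t)-x(t)\|_\alpha\le Ca^H,\qquad\|U(a,t+h)-U(a,t)\|_\alpha\le Ca^{H-\beta}h^\beta .$$
Hence $U(\epsilon,\cdot)\to F$ and $U(N,\cdot)\to0$ in $L^\alpha(\mu;E)$. ∎

Lemmas 4 and 5 complete the proof of Theorem B.

## 5. Every admissible system occurs

Lemma 4 supplies many kernels. It remains to find one from which the point $s$ can be recovered. We use Baire category, as in the category proofs of generator theorems in ergodic theory.

The idea is to add tall, narrow pulses at positions prescribed by a return set. Because $G$ is not unimodular, such pulses can dominate the existing path where they occur and still have small total norm.

### 5.1 The approximation lemma

Identify kernels with their path maps. By (7), they form a complete metric space $\mathcal K\subset L^\alpha(\mu;E)$.

Let $\mathcal H$ be the space of homogeneous $\Phi$ with $|\Phi|\le C\|\cdot\|^\alpha$. Let $\mathcal H_c$ consist of those that are uniformly continuous on bounded sets. If $\Phi\in\mathcal H_c$, then for every $\eta>0$,
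$$|\Phi(x+z)-\Phi(x)|\le\eta\|x\|^\alpha+C_\eta\|z\|^\alpha.\tag{11}$$
To see this, normalize $\|x\|=1$ and treat small and large $z$ separately. We use (11) as in the Brezis–Lieb lemma [BL].

Let $\mathcal A(F)$ be the closure of $\{\Phi(F):\Phi\in\mathcal H\}$ in $L^1(\mu)$. Bounded Lipschitz functions are dense in $L^1$ of any finite measure on $\mathbb P$, so $\mathcal H_c$ gives the same closure.

Fix a separated set $\Sigma$ with $m(\Sigma)<\infty$. For $h\in L^1(G)$ put
$$Q[h](s)=\sum_{\lambda\in\Lambda(s)}|\rho(s,\lambda)|^\alpha h(\lambda),\qquad N_F(h)=\operatorname{dist}_{L^1(\mu)}(Q[h],\mathcal A(F)).$$
By (3), $N_F$ is a seminorm with $N_F(h)\le m(\Sigma)\|h\|_1$.

The isometry $Q\mapsto|\rho(\cdot,\gamma)|^\alpha Q(\cdot\,\gamma)$ of $L^1(\mu)$ takes $Q[h]$ to $Q[h(\gamma^{-1}\cdot)]$, and takes $\Phi(F)$ to $\Phi(F\cdot\gamma)$. So $N_F$ is invariant under left translation. Writing $\chi*h=\int\chi(\gamma)h(\gamma^{-1}\cdot)\,d\gamma$, we get
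$$N_F(\chi*h)\le\|\chi\|_1N_F(h).\tag{12}$$

**Lemma 6.** *For each $\chi\in C_c(G)$, the set $\{F\in\mathcal K:N_F(\chi)=0\}$ is a dense $G_\delta$.*

*Proof.* By (11), the map $F\mapsto\Phi(F)\in L^1(\mu)$ is continuous for $\Phi\in\mathcal H_c$. Hence $F\mapsto N_F(\chi)$ is upper semicontinuous.

Fix $F\in\mathcal K$ and $\epsilon,\eta>0$. We construct kernels $\Pi_\delta$, with norms bounded independently of $\delta$, $\epsilon$ and $\eta$, such that
$$\limsup_{\delta\to0}N_{F+\epsilon\Pi_\delta}(\chi)\le C\eta,$$
where $C$ depends only on $m(\Sigma)$ and $\chi$. By Baire's theorem this suffices. Throughout, $\delta$ runs through the numbers $2^{-n}$.

*Step 1: a pulse and a detector.* Consider the following pulses, indexed by $0<v<1$. If $\alpha\ge1$, take the tent function on $[0,1]$ with apex at $v$. If $\alpha<1$, take $1_{[0,v)}+2\cdot1_{[v,1)}$. Their classes in $\mathbb P$ have trivial stabilizers and pairwise disjoint orbits. Choose one of them, $\psi$, whose orbit is null for the finite measure $\sigma_F$.

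Choose $r'>0$ so small that $\|\chi*h-\chi\|_1<\eta$ for every probability density $h$ supported in $\bigcup_{0\le b\le1}\tau_bV_{r'}\tau_b^{-1}$. Let $\varphi\in C_c(V_{r'})$ be a probability density.

Define $\Phi_0(c\,\psi\cdot\gamma^{-1})=|c|^\alpha\varphi(\gamma)$, and set $\Phi_0=0$ elsewhere. Then $\Phi_0\in\mathcal H$ and $\Phi_0(F)=0$ a.e. The measure $\|\psi\cdot\gamma^{-1}\|^\alpha d\gamma$ is finite, so we can approximate $\Phi_0$ by some $\Phi\in\mathcal H_c$ with
$$\int|\Phi(F)|\,d\mu<\eta\epsilon^\alpha,\qquad\int|\Phi(\psi\cdot\gamma^{-1})-\varphi(\gamma)|\,d\gamma<\eta.\tag{13}$$

*Step 2: a location.* Write $\gamma_\delta=(\delta,b)=\tau_bd_\delta$. We claim that a.e. $b\in[0,1]$ has both of the following properties.

- (i) For $m$-a.e. $y$, no element of $\Lambda(y)\setminus\{\mathrm{id}\}$ fixes $b$.
- (ii) $\delta\int\|F(y)\cdot\gamma_\delta\|^\alpha m(dy)\to0$.

Property (i) follows from Fubini's theorem, since $\Lambda(y)$ is countable. For (ii), let $K_0=([1,2]\times[0,1])^{-1}$. Using $(a,b)d_\delta=(\delta,b)d_a$, then (3), (9) and (1), we get
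$$\begin{aligned}\int_0^1\!\!\int\|F(y)\cdot(\delta,b)\|^\alpha dm\,db&\le C\int\!\!\int_{K_0}\|F(y)\cdot\gamma^{-1}d_\delta\|^\alpha d\gamma\,dm\\&=C\int\#(\Lambda(s)\cap K_0)\,\|F(s)\cdot d_\delta\|^\alpha d\mu\ \le\ C'\int\|F\|^\alpha d\mu .\end{aligned}$$
Multiplying by $\delta=2^{-n}$ and summing over $n$ proves (ii). Fix such a $b$.

*Step 3: the perturbation.* Put
$$\Pi_\delta(s)=\sum_{\lambda\in\Lambda(s)}q_\lambda(s),\qquad q_\lambda(s)=\delta^{-1/\alpha}\rho(s,\lambda)\,\psi\cdot(\lambda\gamma_\delta)^{-1}.$$
This is a sum of pulses over the set $\Sigma\gamma_\delta$, with pulse $\delta^{-1/\alpha}\rho(y,\gamma_\delta)^{-1}\psi$ at the point $y\gamma_\delta$. By (3), the transverse measure of $\Sigma\gamma_\delta$ is the image of $\delta|\rho(y,\gamma_\delta)|^\alpha m(dy)$. So the quantity $A^\alpha$ of Lemma 4 equals $m(\Sigma)|\psi|_*^\alpha$ for every $\delta$.

The sets $\Sigma\gamma_\delta$ are separated with a common parameter, because $\gamma_\delta V_r\gamma_\delta^{-1}\subset\tau_bV_r\tau_b^{-1}$ for every $r$. Thus the $\Pi_\delta$ are kernels, and both bounds of Lemma 4 hold uniformly in $\delta$.

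*Step 4: the terms decouple.* We show that
$$\Phi(F+\epsilon\Pi_\delta)-\Phi(F)-\epsilon^\alpha\sum_\lambda\Phi(q_\lambda)\longrightarrow0\quad\text{in }L^1(\mu).\tag{14}$$
By (3), for every Borel set $B\subset G$,
$$\int\sum_{\lambda\gamma_\delta\in B}\|q_\lambda\|^\alpha d\mu=m(\Sigma)\int_B\|\psi\cdot\gamma^{-1}\|^\alpha d\gamma.\tag{15}$$
By (15), (11) and the uniform tail bound, it suffices to prove (14) with both sums restricted to $\lambda\gamma_\delta\in K$, for a fixed compact $K$. Let $n(s)\le C_K$ be the number of these $\lambda$.

First, (3), (9) and (ii) give
$$\int n(s)\|F(s)\|^\alpha d\mu=\delta\int\!\!\int_K\|F(y)\cdot\gamma_\delta\gamma^{-1}\|^\alpha d\gamma\,dm\longrightarrow0.\tag{16}$$

Second, let $\Sigma'_\delta$ be the set of $y\in\Sigma$ for which some $\lambda\in\Lambda(y)\setminus\{\mathrm{id}\}$ satisfies $\gamma_\delta^{-1}\lambda\gamma_\delta\in K^{-1}K$. Such $\lambda$ lie in a compact set independent of $\delta$, so each $y$ has finitely many candidates. By (i), for a.e. $y$ each candidate satisfies
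$$|\gamma_\delta^{-1}\lambda\gamma_\delta(0)|=|\lambda(b)-b|/\delta\to\infty .$$
Hence $m(\Sigma'_\delta)\to0$, and (3) gives
$$\int_{\{n\ge2\}}\sum_{\lambda\gamma_\delta\in K}\|q_\lambda\|^\alpha d\mu\le C_K\,m(\Sigma'_\delta)\longrightarrow0.\tag{17}$$

On $\{n=0\}$ the restricted expression in (14) vanishes. On $\{n\ge2\}$ it tends to $0$ in $L^1$, by (16) and (17). On $\{n=1\}$, (11) bounds it by $\eta'\|\epsilon q_\lambda\|^\alpha+C_{\eta'}\|F\|^\alpha$ for every $\eta'>0$. Apply (15) and (16), and then let $\eta'\to0$. This proves (14).

*Step 5: conclusion.* Put $h_\delta(\lambda)=\delta^{-1}\varphi(\lambda\gamma_\delta)$. By (3) and (13), the sum $\sum_\lambda\Phi(q_\lambda)$ is within $m(\Sigma)\eta$ of $Q[h_\delta]$ in $L^1(\mu)$. So (13) and (14) give
$$N_{F+\epsilon\Pi_\delta}(h_\delta)\le(1+m(\Sigma))\eta+o(1).$$
The same bound holds for the left translate $\varphi_\delta(\lambda)=\delta^{-1}\varphi(\gamma_\delta^{-1}\lambda\gamma_\delta)$. This is a probability density supported in $\tau_bV_{r'}\tau_b^{-1}$, so $\|\chi*\varphi_\delta-\chi\|_1<\eta$. By (12),
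$$N_{F+\epsilon\Pi_\delta}(\chi)\le m(\Sigma)\eta+\|\chi\|_1(1+m(\Sigma))\eta+o(1).\qquad∎$$

### 5.2 Proof of Theorem A

Section 3 proves necessity. It also gives minimal kernels on the permitted linear and fixed parts. A minimal path map is an isomorphism, so it preserves stabilizers a.e. Minimal kernels on parts of different types therefore combine to a minimal kernel. So we may assume that all stabilizers are discrete.

Let $\Sigma^0$ be the union of a separated cocompact set for the free part and the transversals $Y$ for the cyclic and wave parts. It meets every orbit, and it is a countable union of separated sets. Choose countably many separated Borel sets $\Sigma_i\subset\Sigma^0$, of finite transverse measure, that cover $\Sigma^0$ and separate its points. Choose countably many $\chi_j\in C_c(G)$ that determine Radon measures on $G$.

By Lemma 6 and Baire's theorem, there is a kernel $F$ with $Q_i[\chi_j]\in\mathcal A(F)$ for all $i,j$, where $Q_i$ is defined using $\Sigma_i$. Passing to a.e. convergent subsequences gives homogeneous functions $\Phi_{ij}$ with
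$$Q_i[\chi_j](s)=\Phi_{ij}(F(s))$$
on a common conull set.

On that set $F(s)\ne0$, because some $Q_i[\chi_j](s)$ is nonzero. Suppose that $F(s')=cF(s)$ for two of its points. Then for each $i$, the measures $\sum_{s\lambda\in\Sigma_i}|\rho(s,\lambda)|^\alpha\delta_\lambda$ attached to $s$ and to $s'$ are proportional. Hence $s\lambda\in\Sigma_i$ if and only if $s'\lambda\in\Sigma_i$, for all $i$ and $\lambda$.

Choose $\lambda$ with $s\lambda\in\Sigma^0$. The $\Sigma_i$ cover $\Sigma^0$ and separate its points, so $s\lambda=s'\lambda$. Thus $s=s'$, and $F$ is minimal. ∎

### 5.3 Proof of the Corollary

Consider a system in the form given by Lemma 3. Its dilations act by
$$(y,u)d_a=(\phi_ay,\ u/a+k_a(y)),\qquad\rho((y,u),d_a)=\iota_a(y)\Big(a^{-1}\frac{d(m\circ\phi_a)}{dm}(y)\Big)^{1/\alpha}.$$
The axioms of a system say that $\phi$ is a nonsingular flow, that $\iota$ is a $\pm1$-valued cocycle, and that $k_{ac}=c^{-1}k_a+k_c\circ\phi_a$. The last identity is the definition of a semi-additive functional. Conversely, any such triple defines a system.

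In these coordinates (9) becomes
$$a^{-\kappa}g_y(av)=\iota_a(y)\Big(\frac{d(m\circ\phi_a)}{dm}(y)\Big)^{1/\alpha}g_{\phi_ay}(v+k_a(y))+\mathrm{const}.$$
This is the relation that defines "generated by the flow" in [PT4].

The map $(a,b)\mapsto a$ identifies the stabilizer of $(y,u)$ with the stabilizer of $y$ under $\phi$. So (b) follows from Theorem A.

For (a), where $H=\beta$ is allowed, attach to $x\in E\setminus\{0\}$ the nonzero measure
$$\Big(\int_0^1|x(u+h)-x(u)|^\alpha dh\Big)du.$$
The set of classes for which this measure is finite is invariant. For a mixed moving average it is conull for $\sigma_F$. The classes for which the midpoint of the medians of this measure is $0$ form a set $Y$ as in Lemma 3. So the canonical kernel has the required form. ∎

## 6. Proof of Theorem C

**From a process to a fractal distribution.** Take a representation with $\|f_t-f_u\|_1=|t-u|$. For $u<t<v$ there is equality in the triangle inequality, so $(f_t-f_u)(f_v-f_t)\ge0$ a.e. Hence a.e. path is monotone on the dyadic rationals.

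Changing the signs of paths does not change the law. Using continuity in $L^1$, we may therefore write $f_t(s)-f_u(s)=\xi_s((u,t])$, where the $\xi_s$ are nonzero Radon measures and $\int\xi_s\,d\mu$ is Lebesgue measure.

As in Lemma 2, $I(\Phi)=\int\Phi(\xi_s)\,d\mu$ depends only on the law of $X$ when $\Phi\ge0$ is homogeneous of degree $1$. Therefore
$$I(\Phi\circ T_t)=I(\Phi),\qquad I(\Phi\circ D_c)=c\,I(\Phi).$$

Let $h\ge0$ be a bounded function of measures modulo scalars. By the first identity, $B\mapsto\iint_Bh(T_t\xi_s)\,\xi_s(dt)\,d\mu$ is a multiple of Lebesgue measure. This defines a probability law $P$, depending only on the law of $X$, such that
$$\iint h(T_t\xi_s,t)\,\xi_s(dt)\,\mu(ds)=\iint h(\xi,t)\,dt\,P(d\xi)\tag{18}$$
for all $h\ge0$ of degree $0$ in the measure.

The second identity and the relation $D_cT_t=T_{t/c}D_c$ show that $P$ is invariant under $D_c$.

Given $\mathcal B$, the set $\mathcal B'=\{\xi:T_t\xi\in\mathcal B\text{ for }\xi\text{-a.e. }t\}$ is translation invariant. By (18), each of the statements $P(\mathcal B)=1$ and $P(\mathcal B')=1$ is equivalent to "$\xi_s\in\mathcal B'$ for a.e. $s$". So $P$ is quasi-Palm.

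Finally, (18) with $h(\xi,t)=1_J(t)|\xi^t(f)|/\xi^t(J)$ gives (6).

**An exact mass transport identity.** The quasi-Palm property concerns only null sets. For the converse we show that, together with scale invariance, it implies an exact identity of Mecke's type [Me]. The averaging argument is in the spirit of Mörters and Preiss [MP].

**Lemma 7.** *Let $P$ be a fractal distribution. Let $k\ge0$ be Borel, with $k(c\xi,t)=k(\xi,t)/c$ for $c>0$. Then*
$$\int P(d\xi)\int k(\xi,t)\,\xi(dt)=\int P(d\xi)\int k(T_t\xi,-t)\,\xi(dt).$$

*Proof.* By monotone convergence, we may assume that $k$ vanishes for $|t|>R$ and that $k(\xi,t)\le N/\xi([-2R,2R])$. The two inner integrals, $k_1(\xi)$ and $k_2(\xi)$, are then bounded by $N$.

By the ergodic theorem, the limits
$$\bar k_i(\xi)=\lim_{L\to\infty}\frac1L\int_0^Lk_i(D_{e^{-v}}\xi)\,dv$$
exist $P$-a.e., and $\int\bar k_i\,dP=\int k_i\,dP$. By the quasi-Palm property, for $P$-a.e. $\xi$ they exist at $T_x\xi$ for $\xi$-a.e. $x$.

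Fix such a $\xi$, and let $\varphi\in C_c(\mathbb R)$. Exchanging $x$ and $y$ in the term coming from $k_2$ gives
$$\int\varphi(x)(k_1-k_2)(D_cT_x\xi)\,\xi(dx)=\iint(\varphi(x)-\varphi(y))\,k\Big(D_cT_x\xi,\frac{y-x}c\Big)\,\xi(dy)\,\xi(dx).$$
For $c\le1$, the right side is bounded in absolute value by
$$N\,\xi(\operatorname{supp}\varphi+[-R,R])\sup_{|x-y|\le cR}|\varphi(x)-\varphi(y)|,$$
which tends to $0$ as $c\to0$.

Averaging over $c=e^{-v}$ gives $\int\varphi(x)(\bar k_1-\bar k_2)(T_x\xi)\,\xi(dx)=0$ for every $\varphi$. So $\bar k_1(T_x\xi)=\bar k_2(T_x\xi)$ for $\xi$-a.e. $x$. By the quasi-Palm property again, $\bar k_1=\bar k_2$ holds $P$-a.e. Integrating proves the lemma. ∎

**From a fractal distribution to a process.** Let $h(\xi,u)\ge0$ have degree $0$ in $\xi$. Apply Lemma 7 to
$$k(\xi,v)=\int1_J(t)1_J(t+v)\,\frac{h(\xi^t,t+v)}{\xi^t(J)}\,dt,$$
where fractions with zero denominator are read as $0$. Since $(T_v\xi)^t=\xi^{t-v}$, the result is
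$$\int P(d\xi)\int_J\frac{dt}{\xi^t(J)}\int_Jh(\xi^t,u)\,\xi^t(du)=\int P(d\xi)\int_Jh(\xi^t,t)\,dt.\tag{19}$$

For fixed $J$, formula (6) is the characteristic function of the stable integral of $\xi^t(f)/\xi^t(J)$ with control measure $P\otimes dt|_J$. If $\operatorname{supp}f\subset J'\subset J$, take $h(\xi,u)=1_{J'}(u)|\xi(f)|/\xi(J')$ in (19). This shows that (6) does not depend on $J$. So (6) defines a symmetric $1$-stable process on $\mathbb R$.

Translating $f$ and $J$ together gives stationarity of the increments. Dilating them together, and using the invariance of $P$, gives $1$-self-similarity. The choice $h=1_{(0,1]}(u)$ in (19) shows that $X(1)$ is standard Cauchy.

It remains to see that $X$ determines $P$. As in Lemma 2, the law of $X$ determines the distribution, under $P\otimes dt|_J$, of the probability measure $\nu=\xi^t|_J/\xi^t(J)$. By (19), it also determines the joint distribution of $(\nu,t)$. Take $J=(-2n,2n)$ and restrict to $|t|<n$. Translating $\nu$ back by $t$ recovers the $P$-law of $\xi|_{(-n,n)}$ modulo scalars. Since $n$ is arbitrary, $P$ is determined. ∎

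## 7. Proof of Theorem D

We concatenate finite blocks, each of which imitates $X$ over a long range of scales. The statement is analogous to the theorem of [KSS] that every fractal distribution is generated by a single measure.

Fix real numbers $\theta_1,\dots,\theta_d$ and times $t_1,\dots,t_d\in[0,T]$. Constants below may depend on these, but the construction does not. Put
$$\nabla_ng(u)=\sum_i\theta_i\big(g(u+\lfloor nt_i\rfloor)-g(u)\big).$$
Let $f$ represent $X$. Then $\Psi_n=\|\nabla_nf(u)\|_\alpha^\alpha$ does not depend on $u$, and
$$n^{-H\alpha}\Psi_n\to\Psi:=-\log\mathbb E\exp\Big(i\sum\theta_iX(t_i)\Big).$$

**Step 1: one block.** For $k\ge2$ let $r=2^k$ and $R=2^{k^2}$. Let $A(t)\in L^\alpha(\mu\otimes dv)$, with $v\in[0,1]$, interpolate $t\mapsto f_t$ at the grid $r(\mathbb Z+v)$. Use linear interpolation if $\alpha\ge1$, and the value at the preceding grid point if $\alpha<1$. Then
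$$\|A(t)-f_t\|_\alpha\le Cr^H,\qquad\|A(t)-A(u)\|_\alpha\le Cr^{H-\beta}|t-u|^\beta .$$
For $\alpha<1$, the second bound holds because the mean number of grid points between $u$ and $t$ is $|t-u|/r$. Together the two bounds also give $\|A(t)-A(u)\|_\alpha\le C|t-u|^H$.

Let $u^*$ be the point of $[0,R]$ nearest to $u$, and put
$$z_k(u)=A(u^*)-A((u-R)^*),\qquad\Psi_{k,n}=\frac1{2R}\sum_{u\in\mathbb Z}\|\nabla_nz_k(u)\|_\alpha^\alpha .$$
The function $z_k$ vanishes outside $(0,2R)$. It has the increments of $A$ on $[0,R]$, and those of $-A(\cdot-R)$ on $[R,2R]$. There are three ranges of $n$.

- If $n<r$, there are $O(R)$ nonzero terms, and $\Psi_{k,n}\le Cn^{H\alpha}(n/r)^{(\beta-H)\alpha}$.
- If $n>R$, the bound $\|z_k(u)\|_\alpha\le CR^H$ gives $\Psi_{k,n}\le Cn^{H\alpha}(R/n)^{H\alpha}$.
- If $r\le n\le R$, every term is $O(n^{H\alpha})$. Apart from $O(n)$ values of $u$ near $0$, $R$ and $2R$, each term with $0\le u\le 2R$ differs from $\Psi_n$ by at most $Cn^{H\alpha}(r/n)^{Hp}$. Hence $|\Psi_{k,n}-\Psi_n|\le Cn^{H\alpha}\big((r/n)^{Hp}+n/R\big)$.

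With $j=\log_2n$ and some $c>0$, these bounds combine to
$$n^{-H\alpha}\big|\Psi_{k,n}-\Psi_n1_{\{k\le j\le k^2\}}\big|\le C\big(2^{-c|j-k|}+2^{-c|j-k^2|}+1_{\{H=\beta,\ k>j\}}\big).\tag{20}$$

**Step 2: weights.** Let $w_k=1/(k\ln k\ln2)$ if $H<\beta$, and $w_k=k^{-2}$ if $H=\beta$. Put $W(j)=\sum_{\sqrt j\le k\le j}w_k$. Then $W(j)\to1$ in the first case, and $W(j)\sim j^{-1/2}$ in the second. In both cases $B_n^\alpha\sim n^{H\alpha}W(j)$.

Multiply the right side of (20) by $w_k$ and sum over $k$. The terms with $k<\sqrt j/2$ are exponentially small in $j$. The other exponential terms contribute $O(w_{\lceil\sqrt j/2\rceil})$. The indicator contributes $O(1/j)$. All of these are $o(W(j))$. Therefore
$$B_n^{-\alpha}\sum_kw_k\Psi_{k,n}\to\Psi.\tag{21}$$

**Step 3: scalar sequences.** The operators $\nabla_n$ are uniformly bounded on $\ell^\alpha(\mathbb Z;L^\alpha)$. So we can replace the finitely many nonzero functions $z_k(u)$, $u\in\mathbb Z$, by simple functions while changing $\Psi_{k,n}$ by $O(2^{-k})$, uniformly in $n$.

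Each nonzero value of the resulting simple vector is a finitely supported real sequence. Multiply it by $(w_k\pi/2R)^{1/\alpha}$, where $\pi$ is the measure of the set on which that value is taken. Then replace each such sequence $g$ by $N$ copies of $N^{-1/\alpha}g$, with $N$ so large that all entries are at most $1$ in absolute value.

Listing these sequences for all $k$, we obtain $g_1,g_2,\dots$ with
$$\sum_l\sum_u|\nabla_ng_l(u)|^\alpha=\sum_kw_k\Psi_{k,n}+O(1).\tag{22}$$

**Step 4: concatenation.** Place translates of $g_1,g_2,\dots$ in order on the positive integers, with $N_l$ zeros between $g_l$ and $g_{l+1}$. Choose $N_l\ge2$ strictly increasing, with $\ln N_l\ge\sum_{i\le l+1}\|g_i\|_\alpha^\alpha$. Call the resulting sequence $g$, extended by $0$ to all of $\mathbb Z$.

Given a large $n$, let $l$ be the first index with $N_l>Tn$. A window of length $Tn$ that meets a piece of index greater than $l$ meets no other piece. The first $l$ pieces satisfy $\sum_{i\le l}\|g_i\|_\alpha^\alpha\le\ln N_{l-1}\le\ln(Tn)$. So $\sum_u|\nabla_ng(u)|^\alpha$ differs from the left side of (22) by $O(\ln n)$. By (21),
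$$B_n^{-\alpha}\sum_u|\nabla_ng(u)|^\alpha\to\Psi.\tag{23}$$

Put $c_u=g(u)-g(u-1)$. Apply (22) with $n=d=\theta_1=t_1=1$. It gives
$$\sum_u|c_u|^\alpha\le C\sum_kw_k2^{-k(\beta-H)\alpha}+O(1)<\infty .$$
So the series defining $Y_i$ converges almost surely, and
$$\sum_i\theta_i\sum_{l=1}^{\lfloor nt_i\rfloor}Y_l=\sum_{u\in\mathbb Z}\nabla_ng(u)\,\varepsilon_{-u}.$$
Since $|g|\le1$, the coefficients $\nabla_ng(u)/B_n$ tend to $0$ uniformly in $u$. The characteristic function of the normalized sum, evaluated at $1$, is therefore
$$\exp\Big(-(1+o(1))\,B_n^{-\alpha}\sum_u|\nabla_ng(u)|^\alpha\Big).$$
By (23) it tends to $e^{-\Psi}$. ∎
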